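\documentclass[11pt,reqno]{amsproc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\rim}{rim}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{stassm}[equation]{Standing assumptions}

\begin{document}

\title[Thin walls and the Singer conjecture in degree one]
{Thin walls, the Singer conjecture in degree one, and the identity $D^{1,p}=N^{1,p}+\R$}
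\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the universal cover of a closed, non-flat, nonpositively curved manifold of dimension at least three satisfies $D^{1,p}=N^{1,p}+\R$ for $1\le p\le 2$. The main step is the vanishing of the first $L^2$-Betti number. As a consequence, the Singer conjecture and the inequality $\chi\ge|\sigma|$ hold for all closed nonpositively curved $4$-manifolds. The same conclusions hold for closed aspherical manifolds with hyperbolic fundamental group. The proof turns the level sets of a harmonic function of finite energy into an invariant nested family of walls, and then shows by counting that no such family exists.
\end{abstract}

\medskip
\noindent{\small Mathematics Subject Classification (2020): Primary: 20F65, 58J90. Secondary: 31C20, 46E36, 53C23.}

\tableofcontents

\section{Introduction}

Let $Z$ be an unbounded metric measure space and let $1\le p<\infty$. A function belongs to $D^{1,p}(Z)$ if it is integrable on balls and has an upper gradient in $L^p(Z)$. It belongs to $N^{1,p}(Z)$ if, in addition, it is itself in $L^p(Z)$. The identity $D^{1,p}(Z)=N^{1,p}(Z)+\R$ says that every function of finite $p$-energy has a single value at infinity. It is therefore a strong Liouville property.

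On real hyperbolic $n$-space the identity holds exactly when $p\le n-1$; see \cite[Theorem~5.8]{Str} and \cite{GKS}. Kangasniemi, Kline, Shanmugalingam and Speight \cite{KKSS} asked what this cutoff means geometrically. For their solid hyperbolic fillings the cutoff is a ratio of two growth rates, and it can be prescribed without regard to the topology of the space. In this article we show that topology does constrain the cutoff once a group acts cocompactly.

For the universal cover $\widetilde M$ of a closed $n$-manifold $M$, the case $p=2$ is part of a classical problem. The \emph{Singer conjecture} predicts that if $M$ is aspherical, then its $L^2$-Betti numbers $b^{(2)}_k$ vanish for $k\ne n/2$; see \cite[Chapter~11]{Lu}. In its original form, due to Dodziuk and Singer, it concerns negative or nonpositive sectional curvature. If $\pi_1(M)$ is non-amenable, then $b_1^{(2)}=0$ is equivalent to $D^{1,2}(\widetilde M)=N^{1,2}(\widetilde M)+\R$. In dimension four, the vanishing of $b_1^{(2)}$ is the whole conjecture.

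The conjecture is known in dimension three, by work of Lott and L\"uck \cite{LL} together with geometrization. In higher dimensions it is known for locally symmetric spaces (see \cite{Lu}), under pinching conditions \cite{DX,JX}, and for K\"ahler hyperbolic manifolds \cite{Gr91}. In dimension four it is also known for manifolds built from Coxeter groups or from suitable hierarchies \cite{DO,OS}. To our knowledge, the vanishing of $b^{(2)}_1$ was open for general negatively curved manifolds in every dimension $n\ge4$. Anderson \cite{And} showed that simply connected manifolds of pinched negative curvature can carry $L^2$ harmonic forms outside the middle degree. A proof must therefore use the group action, and ours does so through a finiteness argument.

\subsection{Filling cycles of codimension two}

By a \emph{Poincar\'e duality group of dimension $n$} we mean the fundamental group $G$ of a finite aspherical simplicial complex such that $H^k(G;\Z G)$ is infinite cyclic for $k=n$ and zero otherwise. Fundamental groups of closed aspherical $n$-manifolds are examples. So are torsion-free hyperbolic groups with boundary $S^{n-1}$ \cite{BM}. Let $X$ denote the universal cover of the complex.

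\begin{defn}\label{def:filling}
The group $G$ has \emph{subquadratic filling in dimension $k$} if there are $C<\infty$ and $\theta<2$ such that every integral simplicial $k$-cycle $z$ in $X$ bounds an integral chain of $\ell^1$-norm at most $C\norm{z}_1^{\theta}$.
\end{defn}

We use two known sources of such inequalities, each valid for all $k\ge1$.
\begin{enumerate}
\item[(I1)] If $G$ acts properly, cocompactly and isometrically on a CAT(0) space, then the inequality holds with $\theta=(k+1)/k$. This is the Euclidean isoperimetric inequality of Gromov \cite{Gr83} and Wenger \cite{We}, transferred to simplicial chains by the deformation theorem \cite[Chapter~10]{Ep}.
\item[(I2)] If $G$ is hyperbolic, then the inequality holds with $\theta=1$ \cite{La}.
\end{enumerate}

\subsection{Main results}

In the terminology of \cite{KKSS}, $Z$ is a \emph{$(p,p)$-Sobolev--Poincar\'e space} if there is a constant $C$ such that
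\[
\inf_{c\in\R}\norm{u-c}_{L^p(Z)}\le C\norm{g}_{L^p(Z)}
\]
for all $u\in D^{1,p}(Z)$ and all upper gradients $g$ of $u$.

\begin{theorem}\label{thm:SP}
Let $M$ be a closed Riemannian manifold of dimension $n\ge3$. Suppose that either
\begin{enumerate}
\item[(a)] $M$ has nonpositive sectional curvature and is not flat, or
\item[(b)] $\widetilde M$ is contractible and Gromov hyperbolic.
\end{enumerate}
Then for every $p\in[1,2]$ the manifold $\widetilde M$ is a $(p,p)$-Sobolev--Poincar\'e space. In particular, $D^{1,p}(\widetilde M)=N^{1,p}(\widetilde M)+\R$.
\end{theorem}

Hyperbolic $3$-manifolds show that the range of $p$ is sharp for $n=3$, and hyperbolic surfaces show that $n\ge3$ is needed. The identity fails on $\R^n$ \cite{GKS}, so flat manifolds must be excluded. The theorem rests on the following vanishing result.

\begin{theorem}\label{thm:betti}
Let $G$ be a Poincar\'e duality group of dimension $n\ge3$ with subquadratic filling in dimension $n-2$. Then
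\[
b_1^{(2)}(G)=b_{n-1}^{(2)}(G)=0 .
\]
This applies to every hyperbolic Poincar\'e duality group of dimension $n\ge3$, and to every CAT(0) Poincar\'e duality group of dimension $n\ge4$.
\end{theorem}

\begin{corollary}\label{cor:singer}
Let $M$ be a closed aspherical $4$-manifold. Suppose that $M$ has a Riemannian metric of nonpositive sectional curvature, or a locally CAT(0) metric, or a hyperbolic fundamental group. Then $M$ satisfies the Singer conjecture. Consequently $\chi(M)=b_2^{(2)}\ge0$, and if $M$ is oriented, then its signature satisfies $|\sigma(M)|\le\chi(M)$.

Also, all $L^2$-Betti numbers of a torsion-free hyperbolic group with boundary $S^2$ vanish.
\end{corollary}

In the Riemannian case the weaker inequality $\chi(M)\ge0$ follows from Milnor's computation of the Gauss--Bonnet integrand \cite{Ch}. Theorem~\ref{thm:betti} is deduced from Theorem~\ref{thm:general}, which assumes no duality. We do not prove the Singer conjecture in degrees $2\le k\le n-2$ when $n\ge5$, nor for aspherical manifolds without the filling hypothesis. We also leave open whether Theorem~\ref{thm:SP} extends to $2<p\le n-1$.

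The proof has three steps. Suppose that $f$ is a nonconstant harmonic function of finite energy. By a length--area argument, any other function of finite energy has summable gradient on almost every level set of $f$. In Section~\ref{sec:thin} we cap off distant pieces of such a level set by least-area fillings and pass to a limit. This produces \emph{thin} walls, along which every function of finite energy converges. In Section~\ref{sec:nested} we show that thin walls do not cross at infinity, and we replace them by an exactly nested invariant family. In Section~\ref{sec:betti} we show that two nearby walls of this family can part only along cycles of bounded size. Filling these cycles contradicts the fact that the walls separate.

Several ideas have precedents. Identifying points at infinity that finite-energy functions cannot separate goes back to Gromov \cite[Section~8]{Gr93}, and was developed by Bourdon and Kleiner \cite{BK}. The first step is analogous to Gromov's use of products of $L^2$ one-forms on K\"ahler manifolds \cite{Gr89}. The last step is modelled on Kneser finiteness in the form used by Dunwoody \cite{Dun}, and on the theory of actions on real trees and dendrites \cite{BF,Lev,Bow}. No result from these works is needed in the proof.

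\section{Background}

\subsection{Conventions and standing assumptions}

Let $X$ be a simplicial complex with vertex set $V$ and edge set $E$. Distances are measured in the $1$-skeleton, and the distance between two sets of simplices is the least distance between their vertices. For $A\subset V$ we write $A^c=V\setminus A$. The \emph{wall} $\partial A$ is the set of edges with exactly one endpoint in $A$. A cochain is \emph{finite} if it has finite support. We write $d$ for the coboundary and $\norm{\cdot}_r$ for the $\ell^r$-norm, with each simplex counted once.

\begin{stassm}\label{stassm}
Through the proof of Theorem~\ref{thm:general}, $X$ is an infinite connected simplicial complex. A torsion-free group $G$ acts on $X$, freely on $V$ and with finitely many orbits of simplices. Moreover:
\begin{enumerate}
\item[(A1)] $H^1(X;\Z)=0$.
\item[(A2)] If $\partial A$ is finite, then $A$ or $A^c$ is finite.
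\item[(A3)] There are $C_F<\infty$ and $\theta\in(1,2)$ such that every finite integral $2$-cocycle $\omega$ equals $dc$ for some finite integral $1$-cochain $c$ with $\norm{c}_1\le C_F\norm{\omega}_1^\theta$.
\end{enumerate}
\end{stassm}

We fix an upper bound $\Delta$ for the number of simplices that contain a given vertex.

A \emph{line} is a sequence $\gamma=(\gamma_i)_{i\in\Z}$ of vertices in which consecutive terms are adjacent and each vertex occurs only finitely often. A set $A$ \emph{separates} $\gamma$ if $\gamma_i\in A$ and $\gamma_{-i}\notin A$ for all large $i$. For a $1$-cochain $z$ we put
\[
\langle z,\gamma\rangle=\sum_{i\in\Z}z(\gamma_i,\gamma_{i+1})
\]
whenever only finitely many terms are nonzero.

\begin{lemma}\label{lem:jump}
If $z$ is a finite integral $1$-cocycle and $\gamma$ is a line, then $\langle z,\gamma\rangle=0$.
\end{lemma}

\begin{proof}
By (A1), $z=du$. The function $u$ takes finitely many values, and each level set has a finite wall. By (A2), $u$ is constant outside a finite set.
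\end{proof}

\subsection{Functions of finite energy}

Let $\D$ be the space of functions $h\colon V\to\R$ with $\norm{dh}_2<\infty$. With the norm $(h(o)^2+\norm{dh}_2^2)^{1/2}$, where $o$ is a fixed vertex, it is a separable Hilbert space, and norm convergence implies pointwise convergence. The group acts by $(gh)(v)=h(g^{-1}v)$. If $h\in\D$ and $\Phi\colon\R\to\R$ is Lipschitz, then $\Phi\circ h\in\D$. Since $dh$ tends to zero at infinity, for every fixed $R$ we have
\begin{equation}\label{eq:slow}
\max_{\dist(v,v')\le R}|h(v)-h(v')|\to0\qquad\text{as }v\to\infty .
\end{equation}
For an edge $e$, we let $h(e)$ be the mean of the values of $h$ at its endpoints. By \eqref{eq:slow}, if $h(e)$ converges along an infinite set of edges, then the values at both endpoints converge to the same limit.

A function is \emph{harmonic} if its value at each vertex is the mean of its values at the neighbouring vertices.

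\begin{lemma}\label{lem:line}
If $f$ is harmonic and nonconstant, then there are numbers $a<b$ and a line $\gamma$ such that $f(\gamma_i)\ge b$ and $f(\gamma_{-i})\le a$ for all large $i$.
\end{lemma}

\begin{proof}
Let $a<b$ be two values of $f$. By the maximum principle, every component of the subgraph spanned by $\{f\ge b\}$ is infinite, and so contains a simple ray. The same holds for $\{f\le a\}$. Join two such rays by a finite path.
\end{proof}

\subsection{Taut walls}

Let $A\subset V$. Every triangle has either zero or two sides in $\partial A$. We regard $\partial A$ as a graph by declaring two of its edges adjacent when they are sides of one triangle. If $e,e'$ are adjacent and $e''$ is the third side, then
\begin{equation}\label{eq:third}
|h(e)-h(e')|=\tfrac12|dh(e'')| .
\end{equation}
For $S\subset\partial A$, let $\rim(S)$ be the set of triangles with exactly one side in $S$. The cochain that equals $d\mathbf 1_A$ on $S$ and zero elsewhere has coboundary $\pm1$ on $\rim(S)$ and zero on all other triangles.

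\begin{defn}
A set $\Omega\subset\partial A$ is \emph{taut} if $|S|\le C_F|\rim(S)|^\theta$ for every finite $S\subset\Omega$.
\end{defn}

\begin{lemma}\label{lem:growth}
Let $e\in\partial A$ and $k\ge1$. If the set of edges of $\partial A$ within distance $k$ of $e$ is taut, then it has at least $k$ elements.
\end{lemma}

\begin{proof}
If the component of $e$ in $\partial A$ had fewer than $k$ elements, it would lie within distance $k$ of $e$ and have empty rim. This contradicts tautness. So the component contains a connected set of $k$ edges that includes $e$.
\end{proof}

The next lemma is where $\theta<2$ is used. Set
\[
q=\frac{2\theta}{2-\theta}.
\]

\begin{lemma}\label{lem:sobolev}
There is a constant $C_0$ with the following property. Let $A\subset V$, $h\in\D$, $s\in\R$ and $\eps\ge0$. Suppose that the function $\phi=(|h-s|-\eps)_+$ on $\partial A$ is supported in a finite taut set. Then $\norm{\phi}_{\ell^q(\partial A)}\le C_0\norm{dh}_2$.
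\end{lemma}

\begin{proof}
For a function $\psi$ on $\partial A$ and a triangle $\tau$ with sides $e,e'\in\partial A$, put $\nabla\psi(\tau)=|\psi(e)-\psi(e')|$. If $\psi\ge0$ is supported in a finite taut set, then Minkowski's inequality gives
\[
\norm{\psi}_\theta\le\int_0^\infty|\{\psi>\lambda\}|^{1/\theta}\,d\lambda
\le C_F^{1/\theta}\int_0^\infty|\rim\{\psi>\lambda\}|\,d\lambda=C_F^{1/\theta}\norm{\nabla\psi}_1 .
\]
Apply this to $\psi=\phi^r$ with $r=q/\theta=1+q/2$. We have
\[
\nabla\psi(\tau)\le r\bigl(\phi(e)^{q/2}+\phi(e')^{q/2}\bigr)\nabla\phi(\tau),
\]
so the Cauchy--Schwarz inequality yields $\norm{\phi}_q^{1+q/2}\le C\norm{\phi}_q^{q/2}\norm{\nabla\phi}_2$. Finally, $\norm{\nabla\phi}_2\le\Delta^{1/2}\norm{dh}_2$ by \eqref{eq:third}.
\end{proof}

\section{Thin sets}\label{sec:thin}

\begin{defn}
A set $A\subset V$ is \emph{thin} if $\partial A$ is nonempty and taut, and for every $h\in\D$ there is a number $\xi_A(h)$ such that
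\begin{equation}\label{eq:thin}
\norm{h-\xi_A(h)}_{\ell^q(\partial A)}\le C_0\norm{dh}_2 .
\end{equation}
\end{defn}

By Lemma~\ref{lem:growth} the wall of a thin set is infinite. Hence $\xi_A(h)$ is the limit of $h$ along $\partial A$. In particular, $\xi_A$ is a linear functional on $\D$ with $\xi_A(1)=1$. Complements and translates of thin sets are thin. We have $\xi_{A^c}=\xi_A$ and $\xi_{gA}=g\xi_A$, where $(g\xi)(h)=\xi(g^{-1}h)$.

\subsection{Properties of thin sets}

If $A$ and $B$ are thin, then \eqref{eq:thin} and the triangle inequality give
\begin{equation}\label{eq:overlap}
|\xi_A(h)-\xi_B(h)|\,|S|^{1/q}\le2C_0\norm{dh}_2\qquad\text{for every finite }S\subset\partial A\cap\partial B .
\end{equation}
The convergence along thin walls is uniform in the following sense.

\begin{lemma}\label{lem:uniform}
For every $h\in\D$ and $\eps>0$ there is a finite set $F\subset E$ such that $|h(e)-\xi_A(h)|<\eps$ for all thin sets $A$ and all $e\in\partial A\setminus F$.
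\end{lemma}

\begin{proof}
Choose $k$ with $C_0k^{-1/q}\norm{dh}_2<\eps/2$. By Lemma~\ref{lem:growth} and \eqref{eq:thin}, within distance $k$ of any $e\in\partial A$ there is an edge $e'$ with $|h(e')-\xi_A(h)|<\eps/2$. By \eqref{eq:slow}, we have $|h(e)-h(e')|<\eps/2$ unless $e$ lies in a finite set that depends only on $h$, $k$ and $\eps$.
\end{proof}

\begin{lemma}\label{lem:stab}
An element $g\ne1$ of $G$ fixes at most one functional of the form $\xi_A$ with $A$ thin.
\end{lemma}

\begin{proof}
Suppose that $g$ fixes $\xi_A$ and $\xi_B$, and let $\ell=\xi_A-\xi_B$. Evaluating \eqref{eq:thin} at one edge of each wall shows that $|\ell(h)|\le C\norm{dh}_2$ for all $h\in\D$. Since $g$ has infinite order, the inner product of $d(g^ih)$ with $dh$ tends to zero as $i\to\infty$. Thus $h_N=\frac1N\sum_{i=1}^Ng^ih$ satisfies $\norm{dh_N}_2\to0$, and $\ell(h)=\ell(h_N)\to0$.
\end{proof}

\subsection{Construction of thin sets}

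\begin{proposition}\label{prop:exist}
Let $f\in\D$ be harmonic and nonconstant, and let $a$, $b$ and $\gamma$ be as in Lemma~\ref{lem:line}. For almost every $t\in(a,b)$ there is a thin set $A_t$ that separates $\gamma$ and satisfies $\xi_{A_t}(f)=t$.
\end{proposition}

\begin{proof}
\emph{Step 1: choice of the level.} For $h\in\D$ and $e\in E$, let $m_h(e)$ be the maximum of $|dh|$ over all edges that meet $e$, including $e$ itself. Then $m_h\in\ell^2(E)$, and
\[
\int_\R\ \sum_{e\in\partial\{f>t\}}m_h(e)\,dt=\sum_{e\in E}|df(e)|\,m_h(e)<\infty .
\]
Fix a countable dense set $\D_0\subset\D$ containing $f$. For almost every $t\in(a,b)$,
\begin{equation}\label{eq:summable}
\sum_{e\in\partial\{f>t\}}m_h(e)<\infty\qquad\text{for all }h\in\D_0 .
\end{equation}
Fix such a $t$. Put $z=d\mathbf 1_{\{f>t\}}$, and for $S\subset\partial\{f>t\}$ let $z_S$ be the restriction of $z$ to $S$. The restriction of $z$ to a component of the graph $\partial\{f>t\}$ is a cocycle. Since $\langle z,\gamma\rangle=1$, some component $\Sigma$ satisfies $\langle z_\Sigma,\gamma\rangle\ne0$.

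\emph{Step 2: capping off a distant piece.} Let $F_1\subset F_2\subset\cdots$ be nonempty finite sets that exhaust $\Sigma$. The graph $\Sigma\setminus F_j$ has finitely many components. For each such component $U$, the $2$-cocycle $dz_U$ is finite. By (A3), there is a finite integral cochain $c_U$ with $dc_U=dz_U$. We choose one of least $\ell^1$-norm.

Each $z_U-c_U$ is a cocycle, and $z_\Sigma-\sum_U(z_U-c_U)$ is a finite cocycle. By Lemma~\ref{lem:jump}, there is a component $U=U_j$ with $\langle z_U-c_U,\gamma\rangle\ne0$. By (A1), $z_U-c_U=du$ for an integer-valued function $u$. This function is eventually constant on each of the two tails of $\gamma$, and the two constants differ. Hence, for some integer $k$, either $\{u>k\}$ or its complement separates $\gamma$. Call this set $P_j$.

The set $\Omega_j=\partial P_j\setminus U_j$ is contained in the support of $c_U$, so it is finite. We claim that it is taut. Let $S\subset\Omega_j$, and let $y$ be the restriction of $d\mathbf 1_{\{u>k\}}$ to $S$. On each edge of $S$, the nonzero integer $du=-c_U$ has the same sign as $y$. Therefore
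\[
\norm{c_U+y}_1=\norm{c_U}_1-|S| .
\]
By (A3), $dy=dc'$ for a finite integral cochain $c'$ with $\norm{c'}_1\le C_F|\rim(S)|^\theta$. The cochain $c_U+y-c'$ has the same coboundary as $c_U$. The minimality of $c_U$ now gives $|S|\le\norm{c'}_1$, which proves the claim.

\emph{Step 3: estimates on the capped walls.} Choose $e_j\in U_j$. For $h\in\D_0$, put
\[
s_j(h)=h(e_j),\qquad \eps_j(h)=\sum_{e\in\Sigma\setminus F_j}m_h(e).
\]
Then $\eps_j(h)\to0$ by \eqref{eq:summable}. Since $U_j$ is connected, \eqref{eq:third} gives $|h-s_j(h)|\le\eps_j(h)$ on $U_j$. So Lemma~\ref{lem:sobolev} applies, and
\begin{equation}\label{eq:capped}
\bigl\lVert(|h-s_j(h)|-\eps_j(h))_+\bigr\rVert_{\ell^q(\partial P_j)}\le C_0\norm{dh}_2 .
\end{equation}
Moreover, $|s_j(f)-t|\le\eps_j(f)$, because $e_j\in\partial\{f>t\}$.

Next we show that the walls $\partial P_j$ cannot cross $\gamma$ far away. Let $\delta=\min\{b-t,t-a\}$, and choose $N$ with $N^{1/q}\delta/4>C_0\norm{df}_2$. By \eqref{eq:slow}, there is $i_1$ such that, whenever $|i|\ge i_1$, we have $|f-t|\ge\delta/2$ on all edges within distance $N$ of the edge $\{\gamma_i,\gamma_{i+1}\}$. Let $j$ be so large that $\eps_j(f)\le\delta/8$. For $h=f$, the function in \eqref{eq:capped} is then at least $\delta/4$ on all these edges. In particular, none of them lies in $U_j$. If $\{\gamma_i,\gamma_{i+1}\}$ belonged to $\partial P_j$, then by Lemma~\ref{lem:growth} at least $N$ of these edges would belong to $\partial P_j$, contradicting \eqref{eq:capped}. Thus, for all large $j$,
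\begin{equation}\label{eq:tails}
\gamma_i\in P_j\quad\text{and}\quad\gamma_{-i}\notin P_j\qquad\text{for all }i\ge i_1 .
\end{equation}

\emph{Step 4: passing to the limit.} After passing to a subsequence, $\mathbf 1_{P_j}$ converges pointwise to $\mathbf 1_A$ for some $A\subset V$. By \eqref{eq:tails}, $A$ separates $\gamma$, and so $\partial A\neq\emptyset$. The sets $U_j$ leave every finite set. Hence each finite $S\subset\partial A$ lies in $\Omega_j$ for large $j$, and $\partial A$ is taut.

Evaluating \eqref{eq:capped} at a fixed edge of $\partial A$ shows that $s_j(h)$ is bounded in $j$. After a diagonal argument, $s_j(h)$ converges to a number $\xi_A(h)$ for each $h\in\D_0$, and $\xi_A(f)=t$. Fatou's lemma gives \eqref{eq:thin} for $h\in\D_0$.

Now let $h\in\D$, and let $h_k\in\D_0$ converge to $h$ in norm. The numbers $\xi_A(h_k)$ are bounded, again by evaluation at one edge. Passing to a convergent subsequence and using Fatou's lemma once more gives \eqref{eq:thin} for $h$. So $A_t=A$ is thin.
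\end{proof}

\section{Nested families}\label{sec:nested}

The goal of this section is the following proposition.

\begin{proposition}\label{prop:family}
Suppose that $\D$ contains a nonconstant harmonic function. Then there are a $G$-invariant family $\F$ of subsets of $V$ and a line $\gamma$ with the following properties.
\begin{enumerate}
\item[(F1)] For any $u,v\in V$, the sets $C\in\F$ with $u\in C$ and $v\notin C$ are totally ordered by inclusion.
\item[(F2)] If $A,B\in\F$ are distinct, then $\partial A\cap\partial B$ is finite.
\item[(F3)] For every $A\in\F$ and every finite $F\subset V$, there are $A^-,A^+\in\F$ with $A^-\subsetneq A\subsetneq A^+$ and $A^-\cap F=A^+\cap F$.
\item[(F4)] Some $A\in\F$ separates $\gamma$ and satisfies $\dist(\gamma_i,\partial A)\to\infty$ as $|i|\to\infty$.
\end{enumerate}
\end{proposition}

\subsection{The two sides of a thin wall}

We use the following observation twice. If $\psi\in\D$ vanishes at both endpoints of all but finitely many edges of $\partial A$, then $\psi\mathbf 1_A$ and $\psi\mathbf 1_{A^c}$ belong to $\D$.

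\begin{lemma}\label{lem:sides}
Let $A$ and $B$ be thin sets with $\xi_A\ne\xi_B$. Then one of the sets $A$, $A^c$ contains both endpoints of all but finitely many edges of $\partial B$. Which of the two it is depends only on $A$ and $\xi_B$.
\end{lemma}

\begin{proof}
Choose $h\in\D$ with $\xi_A(h)=0$ and $\xi_B(h)=1$, and let $\psi=\min\{1,(2h-1)_+\}$. Then $\psi\mathbf 1_A\in\D$ by the observation above. At the endpoints of the edges of $\partial B$, the function $\psi$ tends to $1$ and $\psi\mathbf 1_A$ tends to $\xi_B(\psi\mathbf 1_A)$. Hence $\mathbf 1_A$ is eventually equal to $\xi_B(\psi\mathbf 1_A)$ there.
\end{proof}

In the two cases of the lemma we say that $\xi_B$ \emph{lies in} $A$, or in $A^c$, respectively. The four intersections of $A$ or $A^c$ with $B$ or $B^c$ are called the \emph{corners} of $A$ and $B$.

\begin{lemma}\label{lem:corner}
If $A$ and $B$ are thin and $\xi_A\ne\xi_B$, then one of their corners is finite.
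\end{lemma}

\begin{proof}
After taking complements we may assume that $\xi_B$ lies in $A$ and $\xi_A$ lies in $B$. An edge of $\partial(A^c\cap B^c)$ belongs to $\partial A$ or to $\partial B$, and has an endpoint in $A^c\cap B^c$. There are only finitely many such edges. Since $A$ is infinite, (A2) shows that $A^c\cap B^c$ is finite.
\end{proof}

\subsection{Removing the finite corners}

Fix a thin set $B_0$ and put $\eta=\xi_{B_0}$. Choose representatives $v_1,\dots,v_r$ of the orbits of vertices. For $v=gv_i$, put $B_v=gB_0$ and $\eta_v=g\eta$. There is a constant $R_0$ such that each wall $\partial B_v$ contains an edge with both endpoints within distance $R_0$ of $v$. By Lemma~\ref{lem:uniform} and \eqref{eq:slow},
\begin{equation}\label{eq:eta}
\eta_v(h)-h(v)\to0\qquad\text{as }v\to\infty,\quad\text{for every }h\in\D .
\end{equation}
For a thin set $A$ with $\xi_A\notin G\eta$, define
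\[
A^*=\{v\in V:\ \eta_v\text{ lies in }A\}.
\]
Then $(gA)^*=gA^*$ and $(A^c)^*=(A^*)^c$.

\begin{lemma}\label{lem:star}
Let $A$ and $B$ be thin sets whose functionals are not in $G\eta$.
\begin{enumerate}
\item[(i)] If $\xi_A\ne\xi_B$, then one of the corners of $A^*$ and $B^*$ is empty.
\item[(ii)] For every $h\in\D$ and $\eps>0$, all but finitely many $e\in\partial A^*$ satisfy $|h(e)-\xi_A(h)|<\eps$.
\item[(iii)] If $\xi_A\ne\xi_B$, then $\partial A^*\cap\partial B^*$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
Each wall $\partial B_v$ is infinite, so $\eta_v$ cannot lie in two sets with finite intersection. Thus (i) follows from Lemma~\ref{lem:corner}. Part (iii) follows from (ii), applied to a function on which $\xi_A$ and $\xi_B$ differ.

To prove (ii), fix a large integer $k$, to be specified, and let $R=R_0+k+2$. Let $e=\{v,v'\}$, where $\eta_v$ lies in $A$ and $\eta_{v'}$ lies in $A^c$. Suppose first that $\partial A$ has an edge within distance $R$ of $v$. Then Lemma~\ref{lem:uniform} and \eqref{eq:slow} give $|h(e)-\xi_A(h)|<\eps$, provided that $e$ is outside a finite set depending on $R$, $h$ and $\eps$.

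Otherwise the ball of radius $R$ about $v$ is contained in $A^c$ or in $A$. We treat the first case. The second is the same, with $v'$ and $A^c$ in place of $v$ and $A$. Let $S$ be the set of edges of $\partial B_v$ with both endpoints in $A^c$. It is finite because $\eta_v$ lies in $A$, and $|S|\ge k$ by Lemma~\ref{lem:growth}. A triangle in $\rim(S)$ has a second side in $\partial B_v$, which is not in $S$. That side joins $A^c$ to $A$, so it belongs to $\partial A\cap\partial B_v$. Since $\partial B_v$ is taut,
\[
|\partial A\cap\partial B_v|\ge\Delta^{-1}|\rim(S)|\ge\Delta^{-1}(k/C_F)^{1/\theta}.
\]
By \eqref{eq:overlap}, we can choose $k$, depending only on $h$ and $\eps$, so that this forces $|\xi_A(h)-\eta_v(h)|<\eps/2$. By \eqref{eq:eta} and \eqref{eq:slow}, also $|\eta_v(h)-h(e)|<\eps/2$ for all but finitely many $e$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:family}}

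Let $f$, $\gamma$ and the sets $A_t$ be as in Proposition~\ref{prop:exist}. Write $\xi_t=\xi_{A_t}$. These functionals are distinct, since $\xi_t(f)=t$. Take one of the sets $A_t$ as $B_0$.

The group $G$ is countable. Only countably many $\xi_t$ belong to $G\eta$, and by Lemma~\ref{lem:stab} only countably many have nontrivial stabilizer. We discard these, and keep one of the remaining functionals from each orbit. This leaves an uncountable set $T\subset(a,b)$ such that the functionals $g\xi_t$, for $(g,t)\in G\times T$, are pairwise distinct and not in $G\eta$.

Let $t\in T$. We claim that $A_t^*$ separates $\gamma$. Put $\psi=(f-(t+b)/2)_+$. Since $f$ tends to $t$ along $\partial A_t$, we have $\psi\mathbf 1_{A_t^c}\in\D$. This function vanishes at $\gamma_i$ for large $i$. Hence \eqref{eq:eta} gives
\[
\lim_{i\to\infty}\eta_{\gamma_i}(\psi\mathbf 1_{A_t^c})=0,\qquad\liminf_{i\to\infty}\eta_{\gamma_i}(\psi)\ge(b-t)/2 .
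\]
If $\eta_{\gamma_i}$ lay in $A_t^c$, it would take the same value on $\psi$ and on $\psi\mathbf 1_{A_t^c}$. So $\gamma_i\in A_t^*$ for large $i$. The same argument with $\psi=((a+t)/2-f)_+$ shows that $\gamma_{-i}\notin A_t^*$ for large $i$. This proves the claim.

By (A2), the wall $\partial A_t^*$ is infinite, and by Lemma~\ref{lem:star}(ii) the function $f$ tends to $t$ along it. Hence the sets $A_t^*$ are pairwise distinct. Together with \eqref{eq:slow}, this also shows that $\dist(\gamma_i,\partial A_t^*)\to\infty$ as $|i|\to\infty$.

The family $\{gA_t^*:g\in G,\ t\in T\}$ satisfies (F2) by Lemma~\ref{lem:star}(iii). It satisfies (F1) by Lemma~\ref{lem:star}(i): if $C$ and $C'$ both contain $u$ and omit $v$, then their empty corner is $C\setminus C'$ or $C'\setminus C$. It remains to pass to a subfamily that satisfies (F3).

For some fixed $i$, uncountably many of the sets $A_t^*$ contain $\gamma_i$ and omit $\gamma_{-i}$. By (F1) these sets form a chain. Let $\mu$ be a finite measure on $V$ that gives positive mass to every vertex. Then $\mu$ maps the chain injectively and monotonically onto an uncountable subset of $\R$. All but countably many points of this subset are condensation points of it from both sides. Let $\mathcal C$ be the corresponding subchain.

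For each $A\in\mathcal C$ there are $A^-\subsetneq A\subsetneq A^+$ in $\mathcal C$ with $\mu(A^+\setminus A^-)$ as small as we wish. In particular, $A^+\setminus A^-$ can be made to avoid any given finite set. So $\F=\{gA:g\in G,\ A\in\mathcal C\}$ satisfies (F1)--(F4).\qed

\section{Proof of Theorem \ref{thm:betti}}\label{sec:betti}

We deduce Theorem~\ref{thm:betti} from the following more general statement.

\begin{theorem}\label{thm:general}
Under Standing Assumptions~\ref{stassm}, every harmonic function in $\D$ is constant.
\end{theorem}

\subsection{Where two nested walls part}

Let $\F$ be a $G$-invariant family that satisfies (F1)--(F3), and let $A\subsetneq B$ be members of $\F$. The finite set $K=\partial A\cap\partial B$ consists of the edges that join $A$ to $B^c$. The triangles in $\rim(K)$ are exactly those whose vertices can be listed as $(u,w,v)$ with
\[
u\in A,\qquad w\in B\setminus A,\qquad v\notin B .
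\]
We identify each of them with this ordered triple. Call two of them \emph{neighbours} if they share a vertex, and call the components of $\rim(K)$ under this relation \emph{clusters}.

\begin{lemma}\label{lem:cluster}
There are constants $N$ and $N_0$, independent of $A$ and $B$, such that if $|K|>N$, then every cluster has at most $N_0$ triangles.
\end{lemma}

\begin{proof}
Let $\I=\{C\in\F:A\subset C\subset B\}$. For $w\in B\setminus A$, let $\I_w=\{C\in\I:w\in C\}$.

\emph{Step 1: if $|K|$ is large, then $\I_w$ is constant on each cluster.} For a quadruple of vertices $\mathbf x=(u,w,v,w')$, put
\[
\J(\mathbf x)=\{C\in\F:\ u,w\in C\ \text{ and }\ v,w'\notin C\}.
\]
If $\J(\mathbf x)$ is nonempty, then by (F3) it has at least two elements. In that case let $N(\mathbf x)$ be the least value of $|\partial C_1\cap\partial C_2|$ over distinct $C_1,C_2\in\J(\mathbf x)$. This number is finite by (F2), and depends only on the $G$-orbit of $\mathbf x$. There are finitely many orbits of quadruples of diameter at most $2$. Let $N$ be an upper bound for $N(\mathbf x)$ over those with $\J(\mathbf x)\neq\emptyset$.

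Suppose that $(u,w,v)$ and $(u',w',v')$ are neighbours with $\I_w\ne\I_{w'}$. By symmetry we may assume that some $C\in\I$ contains $w$ but not $w'$. Then $C\in\J(\mathbf x)$ for $\mathbf x=(u,w,v,w')$, and $\mathbf x$ has diameter at most $2$.

Let $C'$ be any member of $\J(\mathbf x)$. The sets $A$, $B$ and $C'$ all contain $u$ and omit $v$, so they are comparable by (F1). Since $w\in C'\setminus A$ and $w'\in B\setminus C'$, we get $A\subset C'\subset B$. Hence $K\subset\partial C'$. As this holds for every $C'\in\J(\mathbf x)$, we conclude that $|K|\le N$.

\emph{Step 2: if $(u,w,v)$ and $(u',w',v')=g(u,w,v)$ belong to $\rim(K)$ and $\I_w=\I_{w'}$, then $g=1$.} By (F1), the family
\[
\J=\{C\in\F:\ u,w\in C\ \text{ and }\ v\notin C\}
\]
is a chain. Each of its members is comparable with $A$ and contains $w$, so it contains $A$. Therefore
\[
\I_w=\{C\in\J:C\subset B\},\qquad\text{and likewise}\qquad\I_{w'}=\{C\in g\J:C\subset B\}.
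\]
Since $\I_w=\I_{w'}$, the second formula gives $g^{-1}\I_w=\{C\in\J:C\subset g^{-1}B\}$. Both $B$ and $g^{-1}B$ belong to the chain $\J$. So one of the families $\I_w$ and $g^{-1}\I_w$ contains the other.

Let $P=\bigcap_{C\in\I_w}\partial C$. This set contains the edge $\{u,v\}$. By (F3), the family $\I_w$ contains both $B$ and a proper subset of $B$, so $P$ is finite by (F2). One of the sets $P$ and $g^{-1}P$ contains the other, and they have the same cardinality. Thus $g$ permutes the finite nonempty set $P$, and some power of $g$ fixes a vertex. Since $G$ is torsion-free and acts freely on $V$, we get $g=1$.

By Steps 1 and 2, if $|K|>N$, then the triples in one cluster belong to distinct $G$-orbits. We may therefore take $N_0$ to be the number of orbits of ordered triangles.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Suppose that $\D$ contains a nonconstant harmonic function. Let $\F$ and $\gamma$ be as in Proposition~\ref{prop:family}, and let $A$ be as in (F4). By (A2), $\partial A$ is infinite.

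Consider the $2$-cocycles with values in $\{0,\pm1\}$ whose support consists of at most $N_0$ triangles and is connected through shared vertices. They fall into finitely many $G$-orbits. By (A3), there is a constant $L$ such that each of them is the coboundary of a finite integral cochain supported within distance $L$ of its own support.

By (F4), there is $i_2$ such that every edge $\{\gamma_i,\gamma_{i+1}\}$ with $|i|\ge i_2$ has distance more than $L+1$ from $\partial A$. Let $F\subset V$ be a finite set that contains
\begin{itemize}
\item all vertices within distance $L+2$ of $\{\gamma_i:|i|\le i_2\}$, and
\item the endpoints of $N+1$ edges of $\partial A$.
\end{itemize}
By (F3), there is $B\in\F$ with $A\subsetneq B$ and $A\cap F=B\cap F$. Then $K=\partial A\cap\partial B$ is finite and has more than $N$ elements.

Let $\kappa$ be the restriction of $d\mathbf 1_A$ to $K$. Every edge of $\gamma$ that lies in $\partial A$ has its endpoints in $F$, and so lies in $K$. Hence
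\[
\langle\kappa,\gamma\rangle=\langle d\mathbf 1_A,\gamma\rangle=1 .
\]
The cocycle $d\kappa$ is supported on $\rim(K)$. Any two faces of a $3$-simplex share a vertex, so the restriction $\omega_j$ of $d\kappa$ to each cluster is again a cocycle. By Lemma~\ref{lem:cluster}, $\omega_j=dc_j$, where $c_j$ is a finite integral cochain supported within distance $L$ of the cluster.

Every triangle of $\rim(K)$ has a side in $\partial A$, and has a vertex in $B\setminus A$, which is outside $F$. The first fact shows that $c_j$ vanishes on the edges $\{\gamma_i,\gamma_{i+1}\}$ with $|i|\ge i_2$. The second shows that it vanishes on the remaining edges of $\gamma$. Thus $\kappa-\sum_jc_j$ is a finite integral cocycle whose pairing with $\gamma$ is $1$. This contradicts Lemma~\ref{lem:jump}.
\end{proof}

\subsection{Poincar\'e duality groups}

\begin{proof}[Proof of Theorem~\ref{thm:betti}]
Let $X$ be the universal cover of a finite aspherical complex with fundamental group $G$. The group $G$ is infinite and torsion-free, and (A1) holds because $X$ is contractible.

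The complex $C_c^*(X)$ of finite integral cochains computes $H^*(G;\Z G)$. Since $n\ge3$, every finite $1$-cocycle is the coboundary of a finite cochain. Applying this to $d\mathbf 1_A$ gives (A2).

To verify (A3), consider $C_c^{n-*}(X)$ and the chain complex $C_*(X)$, the latter twisted by the orientation character. Both are bounded complexes of finitely generated free $\Z G$-modules. Their homology is concentrated in degree zero, where the two modules are isomorphic. Hence they are chain homotopy equivalent. In particular, there are chain maps
\[
\Phi\colon C_c^{n-*}(X)\to C_*(X),\qquad\Psi\colon C_*(X)\to C_c^{n-*}(X)
\]
and a homotopy $H$ with $1-\Psi\Phi=dH+Hd$. All three maps are $\Z G$-linear, and therefore bounded in the $\ell^1$-norms.

Let $\omega$ be a finite integral $2$-cocycle. Then $\Phi\omega$ is an $(n-2)$-cycle. By hypothesis, it bounds an integral chain $x$ with $\norm{x}_1\le C\norm{\omega}_1^\theta$, where we may assume that $1<\theta<2$. Then $\omega=d(\Psi x+H\omega)$, and (A3) follows.

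Every $\ell^2$ harmonic $1$-cochain on $X$ is the coboundary of a harmonic function in $\D$. By Theorem~\ref{thm:general} all such cochains vanish, so $b_1^{(2)}(G)=0$. The chain homotopy equivalence above gives $b_{n-1}^{(2)}(G)=b_1^{(2)}(G)$. The last assertion of the theorem follows from (I1) and (I2), since $(n-1)/(n-2)<2$ for $n\ge4$.
\end{proof}

\section{Proofs of Theorem \ref{thm:SP} and Corollary \ref{cor:singer}}

\begin{proof}[Proof of Theorem~\ref{thm:SP}]
Let $G=\pi_1(M)$, and let $X$ be the universal cover of a triangulation of $M$. We have $b_1^{(2)}(G)=0$. This is Theorem~\ref{thm:betti}, except in case (a) with $n=3$, where it follows from \cite{LL} and geometrization. So every harmonic function in $\D$ is constant.

The group $G$ is non-amenable. In case (a), this is because an amenable cocompact group of isometries forces $\widetilde M$ to be flat \cite{AB}. In case (b), $G$ is a non-elementary hyperbolic group. Consequently, for every $p\in[1,\infty)$ there is a constant $C$ such that
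\begin{equation}\label{eq:nonamenable}
\norm{w}_p\le C\norm{dw}_p\qquad\text{for all finitely supported }w\colon V\to\R .
\end{equation}

Let $1\le p\le2$, and let $u\in D^{1,p}(\widetilde M)$ have an upper gradient $g\in L^p(\widetilde M)$. Choose $r$ so that the balls $B(v,r)\subset\widetilde M$, $v\in V$, cover $\widetilde M$, and adjacent vertices are at Riemannian distance at most $r$. Let $h(v)$ be the mean of $u$ over $B(v,r)$. By cocompactness, the balls $B(v,2r)$ have bounded overlap and support a uniform Poincar\'e inequality. Therefore
\begin{equation}\label{eq:discretize}
\norm{dh}_p^p+\sum_{v\in V}\int_{B(v,r)}|u-h(v)|^p\le C\norm{g}_{L^p(\widetilde M)}^p .
\end{equation}
Since $p\le2$, we have $h\in\D$.

By \eqref{eq:nonamenable} with exponent $2$, the subspace $d(\ell^2(V))$ of $\ell^2(E)$ is closed. Let $dw$, with $w\in\ell^2(V)$, be the orthogonal projection of $dh$ onto it. Then $h-w$ is harmonic and belongs to $\D$, so it equals a constant $c$. In particular, $h-c$ tends to zero at infinity.

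For each $\eps>0$ the function $(|h-c|-\eps)_+$ is finitely supported. Applying \eqref{eq:nonamenable} to it and letting $\eps\to0$ gives $\norm{h-c}_p\le C\norm{dh}_p$. Together with \eqref{eq:discretize}, this yields $\norm{u-c}_{L^p(\widetilde M)}\le C\norm{g}_{L^p(\widetilde M)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:singer}]
The group $\pi_1(M)$ is a CAT(0) or hyperbolic Poincar\'e duality group of dimension $4$. It is infinite, so $b_0^{(2)}=b_4^{(2)}=0$. Theorem~\ref{thm:betti} gives $b_1^{(2)}=b_3^{(2)}=0$. The Euler characteristic is the alternating sum of the $L^2$-Betti numbers, so $\chi(M)=b_2^{(2)}$.

If $M$ is oriented, its signature equals the $L^2$-signature of $\widetilde M$. This is due to Atiyah \cite{At} for smooth manifolds, and to L\"uck and Schick \cite{LS} for topological manifolds. The $L^2$-signature is the difference of the von Neumann dimensions of two subspaces of the reduced $L^2$-cohomology in degree $2$. Hence $|\sigma(M)|\le b_2^{(2)}=\chi(M)$.

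Finally, a torsion-free hyperbolic group with boundary $S^2$ is a Poincar\'e duality group of dimension $3$ \cite{BM}. Its $L^2$-Betti numbers vanish in degrees $0$ and $3$ because it is infinite, and in degrees $1$ and $2$ by Theorem~\ref{thm:betti}.
\end{proof}

\end{document}
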